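\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Cor}[Theorem]{Corollary}
\newtheorem{Prop}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[Theorem]{Definition}
\newtheorem{Rem}[Theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\fN}{\mathfrak{N}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\re}{Re}

\title{\bf Eternal Solutions of Kinetic Equations\\
Related to the Smoothing Transformation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We study the evolution equation
\[
\partial_tF_t\ =\ M_\Sigma(F_t)-F_t,
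\]
whose equilibria are the fixed points of the smoothing transformation
$M_\Sigma$, together with its physical prototype, the spatially homogeneous
Boltzmann equation for elastic or inelastic Maxwell molecules. We ask which
solutions exist for all negative times. For the Boltzmann equation we show that,
up to a translation, they are isotropic and correspond bijectively to finite
measures on the interval $(0,2]$ of stable indices. With angular cutoff no moment
is assumed, and the solutions are explicit mixtures of convolutions of stable
laws. Without cutoff we assume only a moment that makes the collision integral
converge. In particular, an eternal solution of the elastic equation with finite
energy is a Maxwellian, which proves Villani's conjecture for Maxwell molecules.
We also show that every elastic solution of unit energy is within $O(t^{-1/2})$ of
some Maxwellian at time $t$, in a weak sense and uniformly in the initial law.
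This rate cannot be improved. The classification holds as well for the Kac
equation and for the symmetric and the nonnegative solutions associated with a
general class of random weights. The main tool is a reverse H\"older inequality
for the mean semigroup of a weighted branching process.
\end{abstract}

\section{Introduction}

Let $T=(T_1,\dots,T_N)$ be a random vector of positive weights whose length
$N<\infty$ may also be random. The \emph{smoothing transformation} $M_\Sigma$ maps
a distribution $F$ on $\R$ to the law of $\sum_iT_iX_i$, the $X_i$ being
independent with law $F$ and independent of $T$. We are concerned with the
evolution equation
\begin{equation}\label{evol}
\partial_tF_t\ =\ M_\Sigma(F_t)-F_t ,
\end{equation}
which for the characteristic functions $\varphi_t$ of the $F_t$ reads
\begin{equation}\label{smooth}
\partial_t\varphi_t(\xi)\ =\ \E\prod_{i=1}^N\varphi_t(T_i\xi)-\varphi_t(\xi).
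\end{equation}
Its prototype is the spatially homogeneous Boltzmann equation for Maxwell
molecules. There $F_t$ is a velocity distribution on $\R^d$, $d\ge2$, and
Bobylev's form of the equation \cite{Bo,BC3} is
\begin{equation}\label{boltz}
\begin{gathered}
\partial_t\varphi_t(\xi)\ =\ \int_{S^{d-1}}
\big(\varphi_t(\xi_1)\varphi_t(\xi_2)-\varphi_t(\xi)\big)\,b(\cos\theta)\,d\sigma,\\
\xi_2:=\tfrac z2(\xi-|\xi|\sigma),\qquad \xi_1:=\xi-\xi_2 .
\end{gathered}
\end{equation}
Here $\theta$ is the angle between $\xi$ and $\sigma$, the Borel function $b\ge0$
is the collision kernel, and $2z-1\in[0,1]$ is the coefficient of restitution.
Collisions are elastic if $z=1$. In that case the \emph{Maxwellians}
$e^{\ii\ip u\xi-c|\xi|^2}$, $u\in\R^d$, $c\ge0$, are equilibria. For isotropic
$F_t$ and integrable $b$, Eq.~\eqref{boltz} reduces to an equation of the form
\eqref{smooth}.

A solution is called \emph{ancient} if it is defined on a left half-line and
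\emph{eternal} if it is defined on $\R$. The simplest eternal solutions of
\eqref{evol} are the fixed points of $M_\Sigma$, studied by Durrett and Liggett
\cite{DL}. Alsmeyer and Meiners \cite{AM} treated the nonnegative ones together
with the solutions of the min-type equation $X\stackrel d=\inf_iX_i/T_i$. They
considered $\alpha$-bounded solutions, for which the Laplace transform or survival
function is $1-O(x^\alpha)$ at the origin, $\alpha$ being the characteristic
exponent of $T$. These were shown to be mixtures of stable or Weibull laws, with
the limit $W^{(\alpha)}$ of Biggins' martingale as mixing variable. Whether the a
priori bound can be dropped was left open there. It was answered affirmatively,
under mild conditions, by Alsmeyer, Biggins and Meiners \cite{ABM}; see also
\cite{AMa} and, for solutions on the whole line, \cite{AM2}. Next in simplicity
are the self-similar solutions, which are fixed points up to a change of scale.
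For the Boltzmann equation they were found by Bobylev and Cercignani
\cite{BC1,BC2,BC3}, and they are studied further in \cite{BCG,CK,BL,BLM,BKM}.

Much less is known about eternal solutions in general. Villani conjectured that an
eternal solution of the elastic homogeneous Boltzmann equation with finite energy
must be stationary, see \cite{Vi}. Cabannes \cite{Ca} proved this for a simplified
model. For Maxwell molecules, Bobylev and Cercignani \cite{BC2} proved it for
solutions with finite moments of all orders, and their self-similar solutions show
that it fails if the energy is infinite. For hard potentials with angular cutoff,
Lu and Mouhot \cite{LM} deduced it from a rate of convergence to equilibrium that
depends on the conserved quantities only. No such rate exists for Maxwell
molecules, as Carlen and Lu \cite{CL} have shown: energy stored at very large
velocities is released arbitrarily late. To our knowledge the conjecture has
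remained open in this case.

The purpose of this article is to determine all ancient solutions, whatever their
energy. Theorem~\ref{main} shows that, for integrable $b$, the ancient solutions of
\eqref{boltz} are exactly
\[
\varphi_t(\xi)\ =\ e^{\ii\ip u\xi}\,
\E\exp\Big(-\int_{(0,2]}|\xi|^\alpha e^{\lambda(\alpha)t}\,W^{(\alpha)}\,\nu(d\alpha)\Big),
\]
where $u\in\R^d$, $\nu$ is a finite measure, and $\lambda$ is an explicit function.
The theorem also covers kernels without cutoff and the symmetric solutions of
\eqref{smooth}. Fixed points and self-similar solutions correspond to measures
$\nu$ with a single atom. Finite energy forces $\nu$ to be concentrated at $2$, and
the conjecture follows. Theorem~\ref{relax} is a sharp quantitative version of it.

The proof has the three steps that Alsmeyer and Mallein \cite{AMa} used for fixed
points: an a priori bound, a theorem of Choquet--Deny type, and an identification.
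The idea of comparing the equation with its linearization at $\varphi\equiv1$ is
Bobylev's \cite{Bo}, and we combine it with the accompanying infinitely divisible
laws of the classical central limit problem. The difficulty is that no single
exponent $\alpha$ governs the solution and that nothing is known about $F_t$ as
$t\to-\infty$. We overcome it by a reverse H\"older inequality
(Lemma~\ref{holder}), which controls the nonlinear terms for all exponents at once.
Measures are also known to parametrize the eternal solutions of the additive
coagulation equation (Bertoin \cite{Be}) and entire solutions of the Fisher--KPP
equation (Hamel and Nadirashvili \cite{HN}, Guo, Wang and Zhou \cite{GWZ}). The
latter results rest on a comparison principle, which is not available for
complex-valued $\varphi_t$.

Section~\ref{Basic} fixes the assumptions and the notion of solution, and
Section~\ref{WBP} introduces the weighted branching process and its mean semigroup.
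The main results are stated and discussed in Section~\ref{Main}.
Section~\ref{Accomp} contains the nonlinear estimates and Section~\ref{Linear} the
passage to the linearized equation. The two theorems are proved in
Sections~\ref{Proofs} and~\ref{Beyond}. Section~\ref{Related} deals with
nonnegative solutions of \eqref{evol}.

\section{Basic assumptions and simple facts}\label{Basic}

Two cases will be treated simultaneously.
\begin{itemize}
\item[(S)] Eq.~\eqref{smooth}, where only \emph{symmetric} distributions are
admitted. We put $d:=1$, $\beta:=\Prob$ and $\xi_i:=T_i\xi$.
\item[(B)] Eq.~\eqref{boltz}, with no symmetry assumed. We put $N:=2$,
$\beta(d\sigma):=b(\cos\theta)\,d\sigma$ and $T_i:=|\xi_i|/|\xi|$, so that
\[
T_1^2=1-z(2-z)\sin^2(\theta/2),\qquad T_2=z\sin(\theta/2).
\]
\end{itemize}
In both cases the equation is $\partial_t\varphi_t=Q\varphi_t$, and we define
\[
Q\varphi(\xi):=\int\Big(\prod_i\varphi(\xi_i)-\varphi(\xi)\Big)d\beta,\qquad
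\lambda(\alpha):=\int\Big(\sum_iT_i^\alpha-1\Big)d\beta .
\]
In case (S) we put $p:=0$ and assume that, for some $q\in(1,2]$,
\begin{gather}
\E\Big(\sum_{i=1}^N(1+T_i^2)\Big)^q<\infty,\tag{A1}\label{A1}\\
\lambda(2q)<q\lambda(2),\tag{A2}\label{A2}\\
\text{there is no $r>1$ such that, $\beta$-a.e., all $T_i$ lie in $r^{\mathbb Z}$.}
\tag{A3}\label{A3}
\end{gather}
In case (B) we put $q:=3/2$ and assume only that, for some fixed $p\in[0,2]$,
\begin{equation}
0<\int\sin^p(\theta/2)\,d\beta<\infty.\tag{A4}\label{A4}
\end{equation}
For $p=0$ this is Grad's cutoff. True Maxwell molecules in $\R^3$ satisfy
\eqref{A4} with any $p>1/2$, and $p=2$ is the usual condition of finite momentum
transfer. These assumptions are in force until the end of Section~\ref{Beyond}.

The Kac equation is \eqref{smooth} with the signed weights $\cos\theta$ and
$\sin\theta$, where $\theta$ is uniform on $[0,2\pi)$. Its gain term is even, so
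the odd part of $\varphi_t$ is proportional to $e^{-t}$ and has to vanish if the
solution is ancient. Hence all its ancient solutions fall under case (S), with
$T=(|\cos\theta|,|\sin\theta|)$ and $q=2$.

\begin{Lemma}\label{auto}
Conditions \eqref{A2} and \eqref{A3} also hold in case {\rm(B)}.
\end{Lemma}

\begin{proof}
The function $g(x):=3x^2-2x^3$ is strictly increasing on $[0,1]$, and
$g(x)+g(1-x)=1$. Since $T_1+T_2>1$ for $0<\theta<\pi$, we obtain
\[
3\lambda(2)-2\lambda(3)=\int\big(g(T_1)+g(T_2)-1\big)\,d\beta>0 .
\]
Condition \eqref{A3} holds because $T_2$ has no atoms under $\beta$.
\end{proof}

If $\beta$ is infinite, let $\beta_n\ne0$ be its restriction to
$\{\theta\ge\theta_n\}$, where $\theta_n\downarrow0$. Otherwise let
$\beta_n:=\beta$. The total mass $|\beta_n|$ is finite. We write $Q_n$ and
$\lambda_n$ for the corresponding versions of $Q$ and $\lambda$. Then
$\lambda_n\to\lambda$ uniformly on $[p,2q]$ and, by the last proof,
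\begin{equation}\label{delta}
q\lambda_n(2)-\lambda_n(2q)\ \ge\ \delta\ >\ 0\quad\text{for all }n
\end{equation}
and a suitable $\delta$. Throughout, $\rho$ stands for $|\xi|$, and functions of
$\rho$ are identified with radial functions of $\xi$. The letter $C$ denotes
constants which depend on the equation but not on $n$, the time or the solution.
Constants that may depend on further data carry an index.

For infinite $\beta$, the integral defining $Q\varphi$ is taken first over the
$\sigma$ with a fixed angle $\theta$ and then over $\theta$. The next estimate,
which is essentially due to Morimoto \cite{Mo}, shows that it converges.

\begin{Lemma}\label{coll}
Let $\varphi$ be the characteristic function of $X$. There are numbers
$\varepsilon_n\to0$ not depending on $X$, with $\varepsilon_n=0$ if $\beta$ is
finite, such that
\[
|Q_n\varphi|\le C\rho^p\,\E|X|^p\quad\text{and}\quad
|Q\varphi-Q_n\varphi|\le\varepsilon_n\rho^p\,\E|X|^p .
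\]
\end{Lemma}

\begin{proof}
Only case (B) with $p>0$ needs an argument. If $X'$ is an independent copy of $X$,
then
\[
\varphi(\xi_1)\varphi(\xi_2)-\varphi(\xi)
=\E\,e^{\ii\ip\xi X}\big(e^{\ii\ip{\xi_2}{X'-X}}-1\big).
\]
Use $|e^{\ii y}-1-\ii y\mathbf 1_{\{p>1\}}|\le2|y|^p$. For fixed $\theta$, the
average of $\xi_2$ is $z\sin^2(\theta/2)\xi$. So the linear term that appears for
$p>1$ has average
\[
\tfrac{\ii z}2\sin^2(\theta/2)\;
\E\big(e^{\ii\ip\xi X}-e^{\ii\ip\xi{X'}}\big)\ip\xi{X'-X}.
\]
Altogether, the average of the integrand is at most
$C\sin^p(\theta/2)\rho^p\,\E|X|^p$ in modulus, and \eqref{A4} applies.
\end{proof}

\begin{Def}
A \emph{solution} on an interval $I$ is a weakly continuous family
$(F_t)_{t\in I}$ of distributions on $\R^d$, symmetric in case (S), such that
$\int|x|^pF_t(dx)$ is locally bounded in $t$ and
$\varphi_t-\varphi_s=\int_s^tQ\varphi_r\,dr$ for all $s,t\in I$.
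\end{Def}

The moment condition is void for $p=0$. For $p=2$ we obtain the Fourier form of the
usual weak solutions with finite energy. In case (B), translates of solutions are
solutions because $\xi_1+\xi_2=\xi$. If $\beta$ is finite, the gain term
$\int\prod_i\varphi(\xi_i)\,d\beta$ is $|\beta|$ times a characteristic function
whenever $\varphi$ is one, and Wild's series provides a solution on $[0,\infty)$,
with $p=0$, for every admissible initial law.

\section{Connection with weighted branching processes}\label{WBP}

Suppose first that $\beta$ is finite, and start with one individual of weight $1$.
Each individual $v$ lives for an exponential time of rate $|\beta|$. It is then
replaced by children whose weights are its own weight $L(v)$ times the entries of
an independent vector $T$ drawn from $\beta/|\beta|$. Let $\mathcal N_s$ be the
population at time $s$. By conditioning on the first split, one sees that
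\begin{equation}\label{mckean}
\varphi_s(\xi)=\E\prod_{v\in\mathcal N_s}\varphi_0(L(v)\xi)
\end{equation}
solves the equation if $\varphi_0$ is radial. For $\alpha\in(0,2]$, the process
\[
W_s^{(\alpha)}:=e^{-\lambda(\alpha)s}\sum_{v\in\mathcal N_s}L(v)^\alpha,\qquad s\ge0,
\]
is a nonnegative martingale of mean one. It converges a.s.\ to
$W^{(\alpha)}:=\liminf_{n\to\infty}W_n^{(\alpha)}$, which is jointly measurable in
$\alpha$ and the sample point.

Now let $\beta$ be arbitrary. For functions $f$ on $\R^d$ which are nonnegative or
of order $1+|\xi|^{2q}$, define
\[
A_nf(\xi):=\int\sum_if(\xi_i)\,d\beta_n,\qquad
P^n_s:=e^{-|\beta_n|s}\sum_{j\ge0}\frac{s^j}{j!}A_n^j .
\]
The semigroup $(P^n_s)$ belongs to the linearization of $Q_n$ at
$\varphi\equiv1$. It commutes with dilations and orthogonal maps, and in case (B)
it fixes linear functions. On radial functions it is the mean semigroup of the
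branching process for $\beta_n$, that is,
\[
P^n_sK(\rho)=\int K(\rho e^{-y})\,\mu^n_s(dy),\qquad
\int e^{-\alpha y}\mu^n_s(dy)=e^{s\lambda_n(\alpha)}\quad(p\le\re\alpha\le2q).
\]
By L\'evy's continuity theorem there is a convolution semigroup $(\mu_s)$ such that
$e^{-\alpha y}\mu_s^n(dy)\to e^{-\alpha y}\mu_s(dy)$ weakly for
$\alpha\in[p,2q]$, and these limits are weakly continuous in $s$. Let $(P_s)$ be
the associated semigroup on radial functions. Then
$P_s\rho^\alpha=e^{s\lambda(\alpha)}\rho^\alpha$, and
\begin{equation}\label{conv}
P^n_sK_n\to P_sK
\end{equation}
whenever $K_n\to K$ locally uniformly on $(0,\infty)$, $K$ is continuous, and
$|K_n|/(\rho^p+\rho^{2q})$ is uniformly bounded.

We need three properties of $P^n_s$. The first is Bobylev's identity \cite{Bo} and
the second is a variant of the Lipschitz estimate in \cite{BCG}.

\begin{Lemma}\label{dual}
Applying $P^n_s$ to a function of $\ip\xi x$ in the variable $\xi$ or in the
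variable $x$ gives the same result. In particular, $P^n_s$ preserves the class of
functions $\int(1-e^{\ii\ip\xi x})\,\Pi(dx)$ with a finite measure $\Pi$.
\end{Lemma}

\begin{proof}
It suffices to consider $A_n$, and case (S) is obvious. In case (B), substitute
for $\sigma$ its image under a reflection that exchanges $\xi/|\xi|$ and $x/|x|$.
\end{proof}

\begin{Lemma}\label{stab}
\begin{itemize}
\item[\rm(a)] Let $|\varphi_t|,|\psi_t|\le1$ and
$\partial_t(\varphi_t-\psi_t)=Q_n\varphi_t-Q_n\psi_t+e_t$ for $t\ge t_0$, in
integrated form. Then
\[
|\varphi_t-\psi_t|\le P^n_{t-t_0}|\varphi_{t_0}-\psi_{t_0}|
+\int_{t_0}^tP^n_{t-r}|e_r|\,dr .
\]
\item[\rm(b)] Let two solutions satisfy $|\varphi_{t_0}-\psi_{t_0}|\le K$, where
$K$ is radial, continuous and of order $\rho^p+\rho^{2q}$. Then
$|\varphi_t-\psi_t|\le P_{t-t_0}K$ for $t\ge t_0$.
\end{itemize}
\end{Lemma}

\begin{proof}
Put $D_t:=|\varphi_t-\psi_t|$. The two gain terms differ by at most $A_nD_t$,
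whence
\[
D_t\le e^{-|\beta_n|(t-t_0)}D_{t_0}
+\int_{t_0}^te^{-|\beta_n|(t-r)}\big(A_nD_r+|e_r|\big)\,dr .
\]
Iteration gives (a), as $D_t\le2$ and $A_n1<\infty$. For (b), apply (a) with the
error terms bounded by Lemma~\ref{coll}, and let $n\to\infty$ using \eqref{conv}.
\end{proof}

In case (B), let $\pi_lf$ be obtained by projecting $f$, on each sphere
$|\xi|=\rho$, onto the spherical harmonics of degree $l$.

\begin{Lemma}\label{angular}
In case {\rm(B)}, $\pi_l$ commutes with $P^n_s$. For each $l\ge1$ there are
$\gamma_l>0$ and positive linear operators $P^{n,l}_s\le P^n_s$ on radial functions
such that $|\pi_lf|\le K$ implies $|\pi_lP^n_sf|\le P_s^{n,l}K$, and
\[
P^{n,l}_s\rho^\alpha\le e^{-\gamma_ls}P^n_s\rho^\alpha
\qquad(p\le\alpha\le2,\ n\ge1,\ s\ge0).
\]
\end{Lemma}

\begin{proof}
For fixed $\theta$, the direction of $\xi_i$ is uniform among the directions making
a certain angle $\phi_i$ with $\xi$. The Funk--Hecke formula therefore gives
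\[
\pi_lA_nf(\xi)=A_n\pi_lf(\xi)=\int\sum_iZ_l(\cos\phi_i)\,\pi_lf(T_i\xi)\,d\beta_n,
\]
where the zonal polynomial $Z_l$ has degree $l$ and satisfies $|Z_l|\le1$ on
$[-1,1]$. Define $P^{n,l}_s$ like $P^n_s$, with the weights $|Z_l(\cos\phi_i)|$
inserted in $A_n$. As $T_i\le1$, the assertions hold with
$\gamma_l:=\int(1-|Z_l(\cos\phi_2)|)T_2^2\,d\beta_1$. This number is positive
because $\cos\phi_2=\sin(\theta/2)$ has no atoms.
\end{proof}

\section{Main results}\label{Main}

\begin{Def}
Let $\fN_0$ be the set of finite measures on $(0,2]$. For $0<r<2$, let $\fN_r$
consist of those $\nu\in\fN_0$ which are concentrated on $(r,2]$ and satisfy
$\int(\alpha-r)^{-1}\nu(d\alpha)<\infty$. Let $\fN_2:=\{c\delta_2:c\ge0\}$. For a
finite measure $\nu$ on $[p,2]$, put
\[
H^\nu_t(\rho):=\int\rho^\alpha e^{\lambda(\alpha)t}\,\nu(d\alpha).
\]
\end{Def}

Note that $P_sH^\nu_t=H^\nu_{t+s}$, so that $H^\nu$ solves the linearized equation.

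\begin{Theorem}\label{main}
Suppose \eqref{A1}--\eqref{A3} in case {\rm(S)} and \eqref{A4} in case {\rm(B)}.
\begin{itemize}
\item[\rm(a)] For each $\nu\in\fN_p$ there is exactly one eternal solution
$\varphi^\nu$ such that, with some constant $C$,
\begin{equation}\label{normal}
|\varphi^\nu_t-e^{-H^\nu_t}|\le C(H^\nu_t)^q\qquad\text{for all }t\in\R.
\end{equation}
It is isotropic. If $\beta$ is finite, then
\begin{equation}\label{formula}
\varphi^\nu_t(\xi)=\E\exp\Big(-\int|\xi|^\alpha e^{\lambda(\alpha)t}\,
W^{(\alpha)}\,\nu(d\alpha)\Big).
\end{equation}
\item[\rm(b)] Every ancient solution equals $e^{\ii\ip u\xi}\varphi^\nu_t(\xi)$ for
a unique pair $(u,\nu)\in\R^d\times\fN_p$, with $u=0$ in case {\rm(S)}.
\item[\rm(c)] For $r\in(0,2]$ and $t\in\R$, the law with characteristic function
$\varphi^\nu_t$ has a finite moment of order $r$ if and only if $\nu\in\fN_r$.
\end{itemize}
\end{Theorem}

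\begin{Cor}\label{villani}
Consider an ancient solution which at one instant has finite energy, or merely
finite moments of all orders $r<2$.
\begin{itemize}
\item[\rm(a)] For the elastic Boltzmann equation and for the Kac equation, it is a
Maxwellian that does not depend on $t$.
\item[\rm(b)] For the inelastic Boltzmann equation, it is a point mass at rest or,
up to a translation and a dilation, the homogeneous cooling state
$\varphi^{\delta_2}_t(\xi)=\varphi_0^{\delta_2}(e^{\lambda(2)t/2}\xi)$.
\end{itemize}
\end{Cor}

The laws found in Theorem~\ref{main} play the role of the infinitely divisible laws
in Khintchine's theorem on triangular arrays.

\begin{Cor}\label{khintchine}
Let $\beta$ be finite and $p=0$. The following are equivalent for a distribution
$F$:
\begin{itemize}
\item[\rm(a)] There are $s_n\to\infty$ and solutions $(F^n_t)_{0\le t\le s_n}$ such
that $F^n_{s_n}\to F$ weakly.
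\item[\rm(b)] The characteristic function of $F$ is
$e^{\ii\ip u\xi}\varphi_0^\nu(\xi)$ for some $\nu\in\fN_0$ and $u\in\R^d$, with
$u=0$ in case {\rm(S)}.
\end{itemize}
\end{Cor}

Thus every limit point, as $t\to\infty$, of a centered and rescaled solution of the
cutoff Boltzmann equation is isotropic about some point and of the form (b),
whatever the initial law.

Our second theorem complements the result of Carlen and Lu \cite{CL}. A solution
may take arbitrarily long to approach its own equilibrium, but it approaches the
\emph{set} of equilibria at a universal rate.

\begin{Theorem}\label{relax}
Consider the elastic Boltzmann equation with $p=2$.
\begin{itemize}
\item[\rm(a)] There is a constant $C$, depending only on $b$ and $d$, with the
following property. For every solution on $[0,\infty)$ with $\int x\,F_0(dx)=0$ and
$\int|x|^2F_0(dx)=1$, and every $t\ge0$, there is $c\in[0,\frac1{2d}]$ such that
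\[
\big|\varphi_t(\xi)-e^{-c|\xi|^2}\big|\le
\frac{C}{\sqrt{1+t}}\,|\xi|^2\big(1+\big|\log|\xi|\big|\big)
\qquad\text{for all }\xi\ne0 .
\]
\item[\rm(b)] If $\beta$ is finite, there is $c_0>0$ such that for every
sufficiently large $t$ some solution as in {\rm(a)} satisfies
$\sup_{|\xi|\le1}|\varphi_t(\xi)-\psi(\xi)|\ge c_0/\sqrt t$ for all Maxwellians
$\psi$.
\end{itemize}
\end{Theorem}

\begin{Rem}
(a) The uniqueness in Theorem~\ref{main}(a) implies
\begin{equation}\label{scaling}
\varphi^\nu_{t+s}(a\xi)=\varphi^{\nu'}_t(\xi),\qquad
\nu'(d\alpha):=a^\alpha e^{\lambda(\alpha)s}\nu(d\alpha),\quad a>0 .
\end{equation}
Hence $\nu=c\delta_\alpha$ gives a self-similar solution. These solutions are the
known ones from \cite{BC2,BC3,BCG,CK,BL}. If $\lambda(\alpha)=0$, they are fixed
points.

\smallskip\noindent
(b) Under \eqref{A1}, condition \eqref{A2} holds for $q$ close to $1$ exactly when
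$2\lambda'(2)<\lambda(2)$. This is Biggins' condition for $W^{(2)}$ to be
nondegenerate, the counterpart of the hypothesis $\E W^{(\alpha)}=1$ in \cite{AM}.
We do not treat weights that violate it, nor solutions of \eqref{evol} that are
neither symmetric nor nonnegative. For the Boltzmann equation there are no such
restrictions. The method is, however, tied to Maxwell molecules and says nothing
about Villani's conjecture for soft potentials.
\end{Rem}

\section{A reverse H\"older inequality and accompanying laws}\label{Accomp}

Call $K:(0,\infty)\to[0,\infty)$ \emph{moderate} if $K(\rho)$ is nondecreasing and
$K(\rho)/\rho^2$ is nonincreasing. Such a function is continuous and satisfies
\[
(1\wedge a^2)K(\rho)\le K(a\rho)\le(1\vee a^2)K(\rho),\qquad a>0 .
\]

\begin{Lemma}\label{holder}
If $K$ is moderate, then $P^n_s(K^q)\le8e^{-\delta s}(P^n_sK)^q$ for all $n$ and
$s\ge0$. The same holds for $P_s$.
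\end{Lemma}

\begin{proof}
By scaling it suffices to evaluate both sides at $\rho=1$. Put
$w(\rho):=(\rho/x)^2$ and $y:=P^n_sw(1)$, where $x>0$ is chosen so that
$y^{q-1}=e^{\delta s}/2$. By \eqref{delta},
$P^n_s(w^q)(1)\le y^qe^{-\delta s}=y/2$. From
$K\ge K(x)(1\wedge w)\ge K(x)(w-w^q)$ we obtain
\[
m:=P^n_sK(1)\ \ge\ K(x)\,y/2 .
\]
Distinguishing $\rho\le x$ and $\rho>x$ shows $K^q\le K(x)^{q-1}(K+K(x)w^q)$.
Therefore
\[
P^n_s(K^q)(1)\le2K(x)^{q-1}m\le2(2/y)^{q-1}m^q\le8e^{-\delta s}m^q .
\]
The argument for $P_s$ is the same.
\end{proof}

Let $\cE$ be the set of L\'evy--Khintchine exponents
\[
h(\xi)=-\ii\ip c\xi+\tfrac12\ip\xi{\Sigma\xi}
+\int\big(1-e^{\ii\ip\xi x}+\ii\ip\xi x\mathbf 1_{\{|x|\le1\}}\big)\Pi(dx)
\]
of infinitely divisible laws on $\R^d$, symmetric ones in case (S). With a standard
Gaussian vector $\Gamma$ in $\R^d$, put
\[
\cK h(\rho):=\E h(\rho\Gamma)=\tfrac12\rho^2\operatorname{tr}\Sigma
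+\int\big(1-e^{-\rho^2|x|^2/2}\big)\Pi(dx).
\]
This function is moderate. As an average of dilations and orthogonal maps, $\cK$
commutes with $P^n_s$. Moving the truncation level in $h$ from $1$ to $1/\rho$
yields a vector $c_\rho$ such that
\begin{equation}\label{lin}
|h(\xi)+\ii\ip{c_\rho}\xi|\le C\,\cK h(\rho)\qquad\text{for all }|\xi|\le\rho .
\end{equation}
In particular, $0\le\re h\le C\,\cK h$.

The next result shows that $e^{-h_t}$ almost solves the nonlinear equation if $h_t$
solves the linear one, with an error that does not grow with the elapsed time.

\begin{Prop}\label{approx}
Suppose that $h_t=P^n_{t-t_0}h_{t_0}\in\cE$ for $t\ge t_0$. Put $k_t:=\cK h_t$ and
\[
G_t(\rho):=k_t(\rho)\ \text{ in case {\rm(S)}},\qquad
G_t(\rho):=k_t(\rho)+\int k_t(T_2\rho)\,d\beta_n\ \text{ in case {\rm(B)}}.
\]
If $|\varphi_t|\le1$ and $\partial_t\varphi_t=Q_n\varphi_t+e_t$, then
\[
|\varphi_t-e^{-h_t}|\le P^n_{t-t_0}|\varphi_{t_0}-e^{-h_{t_0}}|
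+\int_{t_0}^tP^n_{t-r}|e_r|\,dr+CG_t^q .
\]
\end{Prop}

\begin{proof}
With $\Delta:=\sum_ih_t(\xi_i)-h_t(\xi)$ we have
$\partial_th_t(\xi)=\int\Delta\,d\beta_n$, so that
\begin{equation}\label{defect}
R_t:=Q_ne^{-h_t}-\partial_te^{-h_t}=\int J\,d\beta_n,\qquad
J:=e^{-h_t(\xi)}\big(e^{-\Delta}-1+\Delta\big).
\end{equation}
If $h_t(\xi)$ and $h_t(\xi)+\Delta$ both have real part at least $D$, Taylor's
formula gives
\begin{equation}\label{taylor}
|J|\le e^{-D}\min\big(\tfrac12|\Delta|^2,\,2|\Delta|\big).
\end{equation}
We claim that $|R_t|\le CG_t^q$.

In case (S), take $D=0$. Then $|J|\le2|\Delta|^q$ and
$|\Delta|\le Ck_t(\rho)\big(1+\sum_i(1+T_i^2)\big)$, so the claim follows from
\eqref{A1}.

In case (B), put $a_i:=\re h_t(\xi_i)$. Since $\xi=\xi_1+\xi_2$, the drift cancels
and
\begin{equation}\label{product}
\Delta=-\ip{\xi_1}{\Sigma\xi_2}
+\int\big(1-e^{\ii\ip{\xi_1}x}\big)\big(1-e^{\ii\ip{\xi_2}x}\big)\Pi(dx),
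\end{equation}
where $\Sigma$ and $\Pi$ belong to $h_t$. By the Cauchy--Schwarz inequality,
$|\Delta|\le2\sqrt{a_1a_2}$. So we may take $D=(\sqrt{a_1}-\sqrt{a_2})^2$ and find
$|J|\le4e^{-D}\min(a_1a_2,\sqrt{a_1a_2})$. If $a_1\le4a_2$, this is at most $8a_2$.
Otherwise $D\ge a_1/4$, and it is again at most $Ca_2$. Thus
$|J|\le Ca_2(1\wedge a_1)\le Ca_2a_1^{q-1}$. The claim follows from
$a_1\le Ck_t(\rho)$ and $a_2\le Ck_t(T_2\rho)$.

Finally, $G_r$ is moderate and $P^n_{t-r}G_r=G_t$. Lemma~\ref{holder} gives
\[
\int_{t_0}^tP^n_{t-r}|R_r|\,dr\le CG_t^q\int_{t_0}^te^{-\delta(t-r)}dr\le CG_t^q,
\]
and Lemma~\ref{stab}(a) completes the proof.
\end{proof}

To start the approximation we use a compound Poisson law, centered with some care.

\begin{Lemma}\label{center}
Let $\varphi$ be a characteristic function, real in case {\rm(S)}, and let
$\eta\in(0,1)$. There is $c\in\R^d$, with $c=0$ in case {\rm(S)}, such that
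$g(\xi):=1-e^{-\ii\ip c\xi}\varphi(\xi)$, $h(\xi):=g(\xi)-\ii\ip c\xi$ and
$k:=\cK h$ satisfy
\[
|\varphi-e^{-h}|\le\tfrac12|g|^2\le C\eta k+C\eta^{1-q}k^q .
\]
\end{Lemma}

\begin{proof}
The first inequality is $|1-g-e^{-g}|\le\frac12|g|^2$, valid for $\re g\ge0$. In
case (S) the second follows from $0\le g\le2\wedge Ck$.

In case (B), let $X$ have characteristic function $\varphi$. For every $c$, the
Cauchy--Schwarz inequality gives
\begin{equation}\label{cs}
|g|^2\le2\,\Prob(X\ne c)\re g\le C\,\Prob(X\ne c)\,k .
\end{equation}
This suffices if $X$ has an atom of mass at least $1-\eta$, so suppose that it has
none. The function $x\mapsto\max_c\E e^{-x^2|X-c|^2/2}$ is continuous on
$(0,\infty)$. It tends to $1$ as $x\to0$ and to the mass of the largest atom as
$x\to\infty$. Choose $x$ where it equals $1-\eta$, let $c$ be a maximizer, and put
$Y:=X-c$. Then
\[
k(x)=\eta\qquad\text{and}\qquad\E\,Ye^{-x^2|Y|^2/2}=0 .
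\]
For $\rho\ge x$ we have $k\le\eta^{1-q}k^q$, and \eqref{cs} applies. For $\rho<x$,
write
\[
g(\xi)=\E\big(1-e^{\ii\ip\xi Y}+\ii\ip\xi Ye^{-x^2|Y|^2/2}\big).
\]
Considering $x|Y|\le1$ and $x|Y|>1$ separately, we see that the integrand is at
most $3(1\wedge\rho|Y|)(1\wedge x|Y|)$ in modulus. Hence
$|g(\xi)|^2\le Ck(\rho)k(x)=C\eta k(\rho)$.
\end{proof}

\section{The linearized equation}\label{Linear}

In this section we fix a solution $\varphi$ on an interval containing
$(-\infty,0]$. By Lemma~\ref{coll} we may replace $(\beta_n)$ with a subsequence so
that
\[
\int_{-n}^tP^n_{t-r}|Q\varphi_r-Q_n\varphi_r|\,dr\le\kappa_n\rho^p
\qquad(-n\le t\le0),
\]
where $\kappa_n\to0$, and $\kappa_n=0$ if $p=0$. Let $h^n_{-n}$ be the exponent that
Lemma~\ref{center} provides for $\varphi_{-n}$ and $\eta=1/n$. Put
$h^n_t:=P^n_{t+n}h^n_{-n}$. By Lemma~\ref{dual}, $h^n_t\in\cE$. Define $k^n_t$ and
$G^n_t$ as in Proposition~\ref{approx}. Lemmas~\ref{center} and~\ref{holder} give
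\[
P^n_{t+n}|\varphi_{-n}-e^{-h^n_{-n}}|\le\frac Cnk^n_t
+Cn^{q-1}e^{-\delta(t+n)}(k^n_t)^q .
\]
Hence, for each $t\le0$ and all sufficiently large $n$,
\begin{equation}\label{key}
|\varphi_t-e^{-h^n_t}|\le C(G^n_t)^q+\frac Cnk^n_t+\kappa_n\rho^p .
\end{equation}

\subsection{An a priori bound}

The following lemma takes the place of the $\alpha$-boundedness assumed in
\cite{AM}.

\begin{Lemma}\label{bound}
For each $t\le0$ there are $n_t$ and $C_t$ such that
$\sup_{n\ge n_t}G^n_t(\rho)$ is at most $C_t(\rho^p+\rho^2)$ and tends to $0$ as
$\rho\downarrow0$.
\end{Lemma}

\begin{proof}
Drop the indices from $h^n_t$, $k^n_t$ and $G^n_t$. For a function $K\ge0$, put
$K^*(\rho):=\sup_{0<a\le1}a^{-p}K(a\rho)$. If $p=0$, then $k^*=k$. If $p>0$, the
finite $p$th moment of $F_{-n}$ gives $k\le C_{n,t}\rho^p$. In either case $k^*$ is
finite and moderate with $k^*(0+)=0$. Moreover, $G\le Ck^*$, by \eqref{A4} in
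case (B). The function
\[
w(\rho):=\E\big(1-|\varphi_t(\rho\Gamma)|\big)+\sup_n\kappa_n\,\E|\rho\Gamma|^p
\]
does not depend on $n$ and satisfies $w^*\le C_t\rho^p$ and $w^*(0+)=0$.

Apply $x\le1-e^{-x}+x^q$ to $x=\re h(\rho\Gamma)$, take expectations, and use
\eqref{lin} and \eqref{key}. This gives $k\le w+Ck/n+CG^q$, and thus
$k\le2w+C_1(k^*)^q$ for large $n$, with $C_1$ independent of $n$. Since
$a^{-p}k^*(a\rho)^q\le k^*(\rho)^q$ for $a\le1$, it follows that
\[
k^*\le2w^*+C_1(k^*)^q .
\]
Choose $\varepsilon$ with $C_1\varepsilon^{q-1}=1/2$, and $\rho_t>0$ such that
$4w^*<\varepsilon$ on $(0,\rho_t]$. On this interval, $k^*\le\varepsilon$ implies
$k^*\le4w^*<\varepsilon$. So the continuous function $k^*$, which starts from $0$,
cannot reach $\varepsilon$ there. We conclude that $G\le Cw^*$ on $(0,\rho_t]$.
As $G$ is moderate, the lemma follows.
\end{proof}

\subsection{Identification of the limit}

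\begin{Prop}\label{ident}
There are a finite measure $\nu$ on $[p,2]\setminus\{0\}$ and vectors $u_j$, equal
to $0$ in case {\rm(S)}, such that
\[
\big|\varphi_j(\xi)-e^{\ii\ip{u_j}\xi-H^\nu_j(\rho)}\big|\le CH^\nu_j(\rho)^q
\qquad\text{for all integers }j\le0 .
\]
\end{Prop}

\begin{proof}
\emph{Step 1: passage to the limit.} By \eqref{key} and Lemma~\ref{bound}, the
characteristic functions $e^{-h^n_j}$, $n\ge n_j$, are equicontinuous at $0$. Their
laws are therefore tight. Along a subsequence, $h^n_j\to h_j\in\cE$ locally
uniformly for every integer $j\le0$, see \cite[Lemmas 7.7 and 7.8]{Sa}. By
Lemma~\ref{bound} and dominated convergence, $k^n_j\to k_j:=\cK h_j$ and
$G^n_j\to G_j$, where $G_j$ is formed from $k_j$ with $\beta$ in place of
$\beta_n$. The convergence is locally uniform by monotonicity. From \eqref{key} and
\eqref{conv} we obtain
\begin{equation}\label{limit}
|\varphi_j-e^{-h_j}|\le CG_j^q,\qquad k_j=P_1k_{j-1},\qquad
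k_j\le C_j(\rho^p+\rho^2).
\end{equation}

\emph{Step 2: the radial part.} For $t\in\R$, put $k_t:=P_{t-j}k_j$ with any
integer $j\le t\wedge0$. Then $K(t,x):=k_t(e^x)$ is continuous, nonnegative, and
solves $K=K*m$, where $m(ds,dy):=\mathbf 1_{(0,1)}(s)\,\mu_s(dy)\,ds$. The
probability measure $e^{-2y-\lambda(2)s}m(ds,dy)$ has the Fourier transform
\[
(a,v)\mapsto\int_0^1\exp\big(s(\ii a+\lambda(2-\ii v)-\lambda(2))\big)\,ds .
\]
Its modulus is less than $1$ outside the origin, because by \eqref{A3}
\[
\re\lambda(2-\ii v)-\lambda(2)=-\int\sum_iT_i^2\big(1-\cos(v\log T_i)\big)d\beta<0
\qquad(v\ne0).
\]
So $m$ is not carried by a proper closed subgroup of $\R^2$. Deny's theorem
(Theorem~\ref{deny}) gives
$k_t(\rho)=\int e^{\gamma t}\rho^\alpha\,\tau(d\gamma,d\alpha)$, with $\tau$
concentrated on the pairs for which $\int e^{-\gamma s-\alpha y}\,dm=1$. The bound
on $k_0$ in \eqref{limit} shows that $\tau$ is finite and that $\alpha\in[p,2]$
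holds $\tau$-a.e. For such $\alpha$ the condition reads
$\int_0^1e^{(\lambda(\alpha)-\gamma)s}ds=1$, that is, $\gamma=\lambda(\alpha)$.
There is no mass at $\alpha=0$, since $k_0(0+)=0$. Dividing by $\E|\Gamma|^\alpha$,
we obtain a finite measure $\nu$ on $[p,2]\setminus\{0\}$ such that
\begin{equation}\label{radial}
k_t=\cK H^\nu_t\qquad\text{and hence}\qquad G_j\le CH^\nu_j .
\end{equation}
By the uniqueness theorem for Laplace transforms, $\cK$ is injective on continuous
radial functions of polynomial growth. So the spherical mean of $h_j$ is $H^\nu_j$.
In case (S), $h_j$ is even and the proof is complete.

\emph{Step 3: isotropy in case} (B). If $l\ge2$, let $f^n_j:=h^n_j$. If $l=1$, fix
$a\in(0,1)$ and let $f^n_j(\xi):=h^n_j(a\xi)-ah^n_j(\xi)$. Denote the limit of
$f^n_j$ by $f_j$. In both situations linear terms drop out of $\pi_lf^n_j$, so
\eqref{lin} gives $|\pi_lf^n_j|\le C_lk^n_j$. Furthermore,
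$f^n_j=P^n_sf^n_{j-s}$ for $s\in\mathbb N$ and large $n$. As $k_{j-s}$ is a mixture
of powers $\rho^\alpha$, Lemma~\ref{angular} yields
\[
|\pi_lf^n_j|\le C_lP_s^{n,l}k^n_{j-s}
\le C_le^{-\gamma_ls}P^n_sk_{j-s}+C_lP^n_s|k^n_{j-s}-k_{j-s}| .
\]
By \eqref{conv}, the right side tends to $C_le^{-\gamma_ls}k_j$ as $n\to\infty$.
Since $s$ is arbitrary, $\pi_lf_j=0$.

Thus $\pi_lh_j=0$ for $l\ge2$. The function $\pi_1h_j$ is linear on each sphere and
homogeneous of degree one, hence linear. It is purely imaginary, because it is odd
and $h_j(-\xi)=\overline{h_j(\xi)}$. Therefore
$h_j(\xi)=-\ii\ip{u_j}\xi+H^\nu_j(\rho)$, and \eqref{limit} and \eqref{radial} give
the assertion.
\end{proof}

\section{Proofs of Theorem \ref{main} and its corollaries}\label{Proofs}

We use two standard facts about a random vector $X$ with characteristic function
$\varphi$. For $0<r<2$,
\begin{equation}\label{moment}
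\E|X|^r=c_{d,r}\int(1-\re\varphi(\xi))\,|\xi|^{-d-r}d\xi ,
\end{equation}
and $\E|X|^2$ is comparable to $\sup_{|\xi|\le1}(1-\re\varphi(\xi))/|\xi|^2$.

\subsection{Proof of Theorem \ref{main}}

(a) If two eternal solutions $\varphi,\psi$ satisfy a bound of the form
\eqref{normal}, then Lemmas~\ref{stab}(b) and~\ref{holder} show that
$|\varphi_t-\psi_t|$ is at most a constant times
\[
P_s\big((H^\nu_{t-s})^q\big)\le8e^{-\delta s}(H^\nu_t)^q .
\]
Letting $s\to\infty$ proves uniqueness.

For existence, define $H^n_t$ like $H^\nu_t$ with $\lambda_n$ in place of $\lambda$.
Then $H^n_t\in\cE$ and $P^n_sH^n_t=H^n_{t+s}$. Let $\varphi^n$ solve
$\partial_t\varphi^n_t=Q_n\varphi^n_t$ on $[-n,\infty)$ with
$\varphi^n_{-n}=e^{-H^n_{-n}}$. It is radial, and Proposition~\ref{approx} gives
\begin{equation}\label{appn}
|\varphi^n_t-e^{-H^n_t}|\le C(H^n_t)^q,\qquad\text{hence}\qquad
|1-\varphi^n_t|\le CH^n_t .
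\end{equation}
Since $\nu\in\fN_p$, the corresponding laws are tight and have bounded $p$th
moments, uniformly in $n$ and locally uniformly in $t$. By Lemma~\ref{coll}, the
$\varphi^n$ are also locally equicontinuous in $t$. So a subsequence converges
locally uniformly on $\R\times\R^d$. The limit $\varphi^\nu$ is radial and satisfies
\eqref{normal}. It is a solution by Fatou's lemma, Lemma~\ref{coll} and dominated
convergence.

If $\beta$ is finite, we may take $p=0$, and \eqref{mckean} becomes
\[
\varphi^n_t(\xi)=\E\exp\Big(-\int\rho^\alpha e^{\lambda(\alpha)t}\,
W^{(\alpha)}_{t+n}\,\nu(d\alpha)\Big).
\]
For $\nu=\delta_\alpha$, it follows from \eqref{appn} that
$|\E e^{-xW^{(\alpha)}}-e^{-x}|\le Cx^q$ for $x>0$. Thus $\E W^{(\alpha)}=1$, and
$W^{(\alpha)}_s\to W^{(\alpha)}$ in $L^1$ for every $\alpha\in(0,2]$. For general
$\nu$, dominated convergence now gives
$\int\E|W^{(\alpha)}_{t+n}-W^{(\alpha)}|\,\nu(d\alpha)\to0$, which proves
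\eqref{formula}.

\smallskip\noindent
(c) If $\nu\ne0$, then $1-\varphi^\nu_t\sim H^\nu_t$ as $\rho\downarrow0$ by
\eqref{normal}. The assertion follows from \eqref{moment} and the fact stated after
it.

\smallskip\noindent
(b) By \eqref{scaling} we may shift time and assume that the solution $\varphi$ is
defined on $(-\infty,0]$ at least. Take $\nu$ and $u_j$ from
Proposition~\ref{ident}. Near the origin,
$H^\nu_0\le2(1-|\varphi_0|)\le2(1-\re\varphi_0)$. So $\nu\in\fN_p$ by
\eqref{moment} if $0<p<2$, and this is clear if $p\in\{0,2\}$. By
Proposition~\ref{ident} and \eqref{normal}, the solutions $\varphi$ and
$e^{\ii\ip{u_j}\xi}\varphi^\nu$ differ by at most $C(H^\nu_j)^q$ at time $j$.
Lemmas~\ref{stab}(b) and~\ref{holder} give
\[
\big|\varphi_t(\xi)-e^{\ii\ip{u_j}\xi}\varphi^\nu_t(\xi)\big|
\le Ce^{-\delta(t-j)}H^\nu_t(\rho)^q\qquad(t\ge j).
\]
Hence $e^{\ii\ip{u_j}\xi}$ converges uniformly near $\xi=0$ as $j\to-\infty$. It
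follows that $u_j$ tends to some $u$ and that
$\varphi_t(\xi)=e^{\ii\ip u\xi}\varphi^\nu_t(\xi)$.

The vector $u$ is unique because $\varphi^\nu_t$ is positive near the origin. If
$\varphi^\nu_t=\varphi^{\nu'}_t$ for all $t\le0$, then \eqref{normal} implies
$|H^\nu_{-s}-H^{\nu'}_{-s}|\le C(H^{\nu+\nu'}_{-s})^q$. Apply $P_s$, use
Lemma~\ref{holder}, and let $s\to\infty$. This gives $H^\nu_0=H^{\nu'}_0$ and
therefore $\nu=\nu'$.\hfill$\square$

\subsection{Proofs of Corollaries \ref{villani} and \ref{khintchine}}

In Corollary~\ref{villani}, parts (b) and (c) of Theorem~\ref{main} give
$\nu=c\delta_2$. For the elastic equation and the Kac equation, $\sum_iT_i^2=1$.
Hence $\lambda(2)=0$, and $e^{-c\rho^2}$ is a solution satisfying \eqref{normal}.
It must be $\varphi^\nu$. The inelastic case follows from \eqref{scaling}.

In Corollary~\ref{khintchine}, (b) clearly implies (a). Conversely, the gain term is
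a positive measure, so every solution satisfies $F_t\ge e^{-|\beta|s}F_{t-s}$. Under
(a), the laws $F^n_{s_n-s}$ with $s$ in a bounded interval are therefore tight.
Since also $|\partial_t\varphi^n_t|\le2|\beta|$, a subsequence of the
$(F^n_{s_n+t})_{t\le0}$ converges to an ancient solution that equals $F$ at time
$0$. Now apply Theorem~\ref{main}(b).\hfill$\square$

\section{Beyond eternal solutions: Proof of Theorem \ref{relax}}\label{Beyond}

(a) Fix $n$ and put $h_t:=P^n_t(1-\varphi_0)$. Since $\lambda_n(2)=0$, the formula
\[
\E f(V_t):=\int P^n_t\big(|\cdot|^2f\big)\,dF_0
\]
defines the law of a random vector $V_t\ne0$. One may think of it as the velocity
that carries a tagged unit of energy. As $F_0$ is centered, Lemma~\ref{dual} gives
\begin{equation}\label{tag}
h_t(\xi)=\E\,|V_t|^{-2}\big(1-e^{\ii\ip\xi{V_t}}+\ii\ip\xi{V_t}\big).
\end{equation}

The variable $\log|V_t|$ has the law of $\log|V_0|-S_t$, where $S_t$ is independent
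of $V_0$ and has the law $e^{-2y}\mu^n_t(dy)$. This is a compound Poisson law with
the one for $n=1$ as a convolution factor. By the Kolmogorov--Rogozin inequality
\cite[Ch.~III]{Pe}, a sum of $j$ nondegenerate i.i.d.\ variables falls into an
interval of length one with probability $O(j^{-1/2})$, uniformly over such
intervals. With $\eta_t:=(1+t)^{-1/2}$, it follows that, for all $a\in\R$ and
$\rho>0$,
\begin{equation}\label{kr}
\Prob(a\le\log|V_t|\le a+1)\le C\eta_t,\qquad
\E\min\Big(\rho|V_t|,\frac1{\rho|V_t|}\Big)\le C\eta_t .
\end{equation}
For $x,y\in\R^d$, the function $\omega\mapsto\ip x\omega\ip y\omega-\ip xy/d$ is a
spherical harmonic of degree two. So Lemma~\ref{angular} shows that
\begin{equation}\label{iso}
\Big|\E\Big(\frac{\ip x{V_t}\ip y{V_t}}{|V_t|^2}-\frac{\ip xy}d\Big)
\mathbf 1_{\{\rho|V_t|\le1\}}\Big|\le2e^{-\gamma_2t}|x||y| .
\end{equation}

On $\{\rho|V_t|\le1\}$ the integrand in \eqref{tag} is
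$\ip\xi{V_t}^2/(2|V_t|^2)+O(\rho^3|V_t|)$. On the complement its modulus is at most
$2\rho/|V_t|$. By \eqref{kr} and \eqref{iso}, $h_t(\xi)$ is thus within
$C\eta_t\rho^2$ of $\rho^2\Prob(\rho|V_t|\le1)/(2d)$. With
$c_n:=\Prob(|V_t|\le1)/(2d)$, another use of \eqref{kr} gives
\begin{equation}\label{hlin}
|h_t(\xi)-c_n\rho^2|\le C\eta_t\rho^2(1+|\log\rho|).
\end{equation}
Similarly, \eqref{product} becomes
$\Delta=\E|V_t|^{-2}(1-e^{\ii\ip{\xi_1}{V_t}})(1-e^{\ii\ip{\xi_2}{V_t}})$. Here the
integrand is $-\ip{\xi_1}{V_t}\ip{\xi_2}{V_t}/|V_t|^2+O(T_2\rho^3|V_t|)$ on
$\{\rho|V_t|\le1\}$, and its modulus is at most $2T_2\rho/|V_t|$ elsewhere. Elastic
collisions have $\ip{\xi_1}{\xi_2}=0$, so $|\Delta|\le CT_2\eta_t\rho^2$. By
\eqref{defect}, \eqref{taylor} and \eqref{A4}, we obtain
$|R_t|\le C\eta_t^2\rho^4$.

Moreover, $|\varphi_0-e^{-h_0}|\le\rho^4/8$ and
$\lambda_n(4)=-2\int T_1^2T_2^2\,d\beta_n\le\lambda_1(4)<0$. Lemmas~\ref{stab}(a)
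and~\ref{coll} now yield
\begin{equation}\label{hnon}
\begin{split}
|\varphi_t-e^{-h_t}|&\le C\rho^4\Big(e^{\lambda_1(4)t}
+\int_0^t\frac{e^{\lambda_1(4)(t-r)}}{1+r}\,dr\Big)+C_t\varepsilon_n\rho^2\\
&\le C\eta_t^2\rho^4+C_t\varepsilon_n\rho^2 .
\end{split}
\end{equation}
Combine this with \eqref{hlin} and let $n\to\infty$ along a subsequence on which
$c_n$ converges. This proves (a) when $\eta_t\rho^2\le1$. Otherwise (a) is trivial,
the left side being at most $2$.

\smallskip\noindent
(b) For $R\ge1$, let $F_0$ put mass $R^{-2}$ uniformly on the sphere of radius $R$
and the remaining mass at the origin. Then $h_t(\xi)=\rho^2\Phi_t(\rho R)$, where
\[
\Phi_t(R):=\E\chi(Re^{-S_t}),\qquad\chi(y):=y^{-2}\,\E(1-\cos y\omega_1),
\]
and $\omega$ is uniform on $S^{d-1}$. We have $0\le\chi\le\chi(0+)=\frac1{2d}$ and
$\chi(\infty)=0$. The variable $S_t$ has mean $at$ with $a>0$ and variance of order
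$t$. By Chebyshev's inequality there is $B$ such that, for large $t$,
\[
\Phi_t(R)\ge\tfrac1{3d}\ \text{ if }\log R\le at-B\sqrt t,\qquad
\Phi_t(R)\le\tfrac1{6d}\ \text{ if }\log R\ge at+B\sqrt t .
\]
So there is $R\ge1$ with $|\Phi_t(R)-\Phi_t(R/2)|\ge c'/\sqrt t$, where $c'>0$ does
not depend on $t$.

For this $R$, suppose that $\varphi_t$ is within $\varepsilon$ of
$e^{\ii\ip u\xi-c\rho^2}$ on the unit ball. Compare moduli at $\rho=1$ and
$\rho=1/2$, using \eqref{hnon} with $\varepsilon_n=0$. Both $e^{-\Phi_t(R)}$ and
$e^{-\Phi_t(R/2)}$ are then within $C(\varepsilon+1/t)$ of $e^{-c}$. Therefore
$c'/\sqrt t\le C(\varepsilon+1/t)$, and (b) follows.\hfill$\square$

\section{Related results for nonnegative solutions}\label{Related}

We return to distributions on $[0,\infty)$, the setting of \cite{DL} and \cite{AM}.
The function $\lambda$ and the variables $W^{(\alpha)}$ are defined as in case (S).

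\begin{Theorem}\label{nonneg}
Suppose \eqref{A3} and that $\E(N+\sum_iT_i)^q<\infty$ and
$\lambda(q)<q\lambda(1)$ for some $q\in(1,2]$. Then the ancient solutions of
\eqref{evol} consisting of distributions on $[0,\infty)$ are exactly those with
Laplace transforms
\begin{equation}\label{laplace}
\psi_t(x)=\E\exp\Big(-\int_{(0,1]}x^\alpha e^{\lambda(\alpha)t}\,
W^{(\alpha)}\,\nu(d\alpha)\Big),
\end{equation}
where $\nu$ is a finite measure. The solution determines $\nu$.
\end{Theorem}

\begin{proof}
If $X\ge0$ has Laplace transform $\psi$ and $\Gamma$ is an independent standard
Gaussian variable, then $\psi(\xi^2)$ is the characteristic function of
$\sqrt{2X}\,\Gamma$. So a family $(\psi_t)$ of Laplace transforms belongs to a
solution of \eqref{evol} if and only if $\psi_t(\xi^2)$ solves \eqref{smooth} with
the weights $\sqrt{T_i}$. These weights satisfy \eqref{A1}--\eqref{A3}, and
Theorem~\ref{main} gives \eqref{laplace} with a unique $\nu$. Conversely, the
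exponent in \eqref{laplace} is a.s.\ a Bernstein function of $x$ vanishing at
$0+$. Hence \eqref{laplace} defines Laplace transforms of distributions, and they
form a solution by Theorem~\ref{main}(a).
\end{proof}

The solution \eqref{laplace} is stationary if and only if $\nu$ is carried by the
zeros of $\lambda$. Since $\lambda$ is strictly convex and
$\lambda(q)<q\lambda(1)$, it has at most one zero in $(0,1]$, the characteristic
exponent of $T$. The stationary case of Theorem~\ref{nonneg} is thus the familiar
description of the fixed points as mixtures of stable laws \cite{DL,AM,ABM}.

\begin{appendix}
\section{Appendix: Deny's Theorem}

The result below is the Euclidean case of the main theorem of \cite{De}. In
contrast to the Choquet--Deny theorem, it requires no boundedness.

\begin{Theorem}[cf.\ \cite{De}]\label{deny}
Let $m$ be a positive Radon measure on $\R^k$ which is not carried by a proper
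closed subgroup. Let $K:\R^k\to[0,\infty)$ be continuous with
$K(x)=\int K(x-y)\,m(dy)$ for all $x$. Then there is a positive measure $\tau$,
concentrated on $\{a\in\R^k:\int e^{-\ip ay}m(dy)=1\}$, such that
$K(x)=\int e^{\ip ax}\,\tau(da)$ for all $x$.
\end{Theorem}
\end{appendix}

\end{document}
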